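# The topological characterization of real algebraic sets is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm decides whether a finite simplicial complex is homeomorphic to a real algebraic set. The proof rests on the construction of a polyhedron which is homeomorphic, but not semialgebraically homeomorphic, to a real algebraic set. The obstruction is global, and it is obtained from the link operator on algebraically constructible functions.

&nbsp;

The first restriction on the topology of singular real algebraic sets was found in 1970 by Sullivan [Su]: every link has even Euler characteristic. In dimension at most two there is no other restriction [BD], [AK3]. In 1992 Akbulut and King [AK3] settled dimension three by means of four further local invariants. In 1996 McCrory and Parusiński [MP1] derived these invariants from the ring of algebraically constructible functions, and obtained necessary conditions in every dimension. In dimension four their method gives $2^{43}-43$ independent local conditions [MP2].

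In the other direction, large classes of spaces are known to be homeomorphic to real algebraic sets, among them all closed PL manifolds [AK2], [AT]; see also [GT]. The common aim of this work has been a list of conditions which tells whether a given polyhedron is homeomorphic to a real algebraic set (*cf.* [MP3]). We show that no effective list exists.

**Theorem A.** *There is an integer $d$ such that no algorithm decides whether a finite simplicial complex of dimension $d$ is homeomorphic to a real algebraic set. The complexes of dimension $d$ which are not homeomorphic to real algebraic sets do not form a recursively enumerable set.*

This is not a formal consequence of the unsolvability of the homeomorphism problem for manifolds, since those manifolds are all algebraic. It comes from a failure of the Hauptvermutung.

**Theorem B.** *There is a finite simplicial complex which is homeomorphic to a real algebraic set, but which is not semialgebraically homeomorphic to any real algebraic set.*

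The dimension $d$ is large and we do not compute it. We make no claim about dimension four, or about the decision problem for semialgebraic homeomorphism.

In section 1 we associate an Euler function to a family of algebraically constructible signs. Its values are determined by the topology at some points and not at others.

In section 2 we give a criterion for attaching a manifold to an algebraic set. It is in the spirit of Akbulut and King's theorem on isolated singularities [AK1], and its proof uses cutting and pasting as in [KKNO].

In section 3 we construct a homeomorphism of polyhedra which changes the parity of the Euler characteristic of the generic fibre of a map to $S^2$. The role of lower $K$-theory in such questions was discovered by Anderson and Hsiang [AH]. The invariant we use is a semicharacteristic, as in Lee [Le] and Davis [Da].

In section 4 we combine these results to obtain a version of Theorem B for spaces equipped with signs. In section 5 we encode the signs in the topology and prove both theorems.

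The algebraic construction behind section 2 is given in an appendix. It uses Mostowski's separation theorem and Barrington's commutator trick [Ba].

A *polyhedron* is a compact semialgebraic set, and semialgebraic maps are continuous. We write $\chi$ for the Euler characteristic with compact supports, $\equiv$ for congruence modulo 2, and $\mathfrak N_*$ for unoriented bordism. Our references for real algebraic and Nash geometry are [BCR] and [Sh].

## 1. Signs and Euler functions

Let $\varphi$ be a constructible function on a polyhedron $X$. Its link $\Lambda\varphi(x)$ is the Euler integral of $\varphi$ over a small sphere about $x$, and its dual is $D\varphi=\varphi-\Lambda\varphi$. We use the following properties [MP1, §1 and Appendix].

- $D^2=1$ and $\int\Lambda\varphi=0$, and $\Lambda$ commutes with pushforward.
- Modulo 2, $\Lambda$ commutes with restriction to a generic fibre of a semialgebraic map.
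- If an arbitrary homeomorphism carries $\varphi$ to a constructible function $\varphi'$, then it carries $\Lambda\varphi$ to $\Lambda\varphi'$.

For external products $D(\varphi\times\psi)=D\varphi\times D\psi$, as one checks on simplices. We call $\varphi$ *Euler* if $\Lambda\varphi\equiv0$, and we call $X$ Euler if $\mathbf 1_X$ is.

If $X$ is a compact algebraic set, $A(X)$ denotes the ring of algebraically constructible functions. These are the integer combinations of functions $f_*\mathbf 1_Z$, with $Z$ compact algebraic and $f$ regular. By [MP1, §2] this ring is stable under $\frac12\Lambda$ and $D$, and it contains the characteristic functions of Zariski constructible sets. The set on which an element of $A(X)$ is odd is Zariski constructible. By [PS], $A(X)$ consists of the sums of signs of polynomials.

**1.1. Definition.** A *colouring* of a polyhedron $Z$ is a constructible map $\kappa:Z\to\mathbf F_2^n$, $n\ge1$. Its *signs* are the functions $\sigma_i=(-1)^{\kappa_i}$. We say that $Z$ is *algebraically coloured* if it is a semialgebraic subset of a compact algebraic set $X$, and every $\sigma_i$, extended by zero, belongs to $A(X)$.

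**1.2. Proposition.** *Let $Z$ be algebraically coloured, and let $\psi:\mathbf F_2^n\to\{0,1\}$. There is an Euler function $\Psi$ on $Z$ with the following property. Suppose that $y\in Z$, and that $\lambda:\mathbf F_2^n\to\{0,1\}$ satisfies*
$$\psi(\alpha+\beta)\equiv\lambda(\alpha)+\lambda(\beta)\tag{1.3}$$
*for all colours $\alpha,\beta$ which occur in some neighbourhood of $y$. Then $\Psi(y)\equiv\Lambda(\lambda\circ\kappa)(y)$.*

*Proof.* The set $Z$ is the odd set of $\sigma_1$, so it is Zariski constructible. For $\varepsilon_j=\pm1$ we have $\sum_{j=1}^m\varepsilon_j=m-1+\prod\varepsilon_j$ modulo 4. Hence $Z$ is a finite disjoint union of nonsingular Zariski locally closed sets $S$, on each of which every $\sigma_i$ is the sign of a nowhere zero polynomial $g_i$.

By resolution of singularities, $S$ is dense in a compact nonsingular algebraic set $V$ with the following properties. The inclusion extends to a regular map $f:V\to Z$. The complement $V\setminus S$ is a union of nonsingular hypersurfaces $E_j$ with normal crossings. The $g_i$ are locally monomials times units.

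Let $d_j\in\mathbf F_2^n$ be the vector of orders of the $g_i$ along $E_j$, and let $E_j^\circ$ be the part of $E_j$ which lies on no other component. Put
$$\Psi=\sum_S\sum_j\psi(d_j)\,f_*\mathbf 1_{E_j^\circ}.$$
This function is algebraically constructible, and so it is Euler.

Let $\varphi_S$ be the function on $V$ equal to $\lambda\circ\kappa$ on $S$ and to zero elsewhere. Then $\Lambda(\lambda\circ\kappa)=\sum_Sf_*\Lambda\varphi_S$. Suppose that $v\in f^{-1}(y)$ lies on exactly $r$ of the $E_j$. If $r=0$ then $\Lambda\varphi_S(v)$ is even. Otherwise it is congruent to the sum of the values of $\varphi_S$ on the $2^r$ orthants at $v$. Pair these orthants across one component $E_j$. The colours in each pair differ by $d_j$, so by (1.3) the sum is congruent to $2^{r-1}\psi(d_j)$. Thus $\Lambda\varphi_S\equiv\sum_j\psi(d_j)\mathbf 1_{E_j^\circ}$ on $f^{-1}(y)$. ∎

## 2. Attaching manifolds to algebraic sets

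We shall often use *algebraic blowing down* [AK3, 2.6.1]. If $E$ is an algebraic subset of a compact algebraic set $V$ and $f:E\to Y$ is regular, then $Y\cup_fV$ is an algebraic set. It contains $Y$ as an algebraic subset, and the map $V\to Y\cup_fV$ is regular, and biregular on $V\setminus E$.

Manifolds in this section are semialgebraic and of class $C^1$, so they can be cut and glued. They have Nash structures, and $C^1$ semialgebraic maps have Nash approximations in the Whitney topology [Sh, Chapters II and III]. Corners are rounded without comment.

Let $Y\subset\mathbf R^n$ be a compact algebraic set. A *manifold over* $Y$ is a manifold $U$ with a bounded semialgebraic map $\pi:U\to\mathbf R^n$ whose limit set lies in $Y$. Here the *limit set* consists of the limits of $\pi(u_i)$ for sequences $u_i$ which leave every compact subset of $U$. Let $U^+$ be the one point compactification of $U$. The union of $Y\times\{\infty\}$ and the graph of $\pi$ in $\mathbf R^n\times U^+$ is a polyhedron, denoted by $Y\cup_\pi U$.

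An *isomorphism* is a semialgebraic diffeomorphism which preserves $\pi$ up to an error tending to zero at infinity. It induces a semialgebraic homeomorphism of the spaces $Y\cup_\pi U$.

We call $U$ *algebraic* if it is isomorphic to a nonsingular algebraic set with $\pi$ regular. In that case $\pi$ extends regularly to a nonsingular compactification of $U$. By blowing down, $Y\cup_\pi U$ is then semialgebraically homeomorphic to an algebraic set which contains $Y$ as an algebraic subset.

A manifold $U$ of dimension $k$ over $Y$ has two invariants. The first is the function $\ell_U=(\Lambda\mathbf 1_U)|_Y$, computed in $Y\cup_\pi U$. The second is defined when the limit set lies in a polyhedron $\Sigma$. A high level set of a proper function on $U$ is mapped by $\pi$ to a neighbourhood which retracts to $\Sigma$, and this gives a class $\partial[U]\in\mathfrak N_{k-1}(\Sigma)$.

**2.1. Theorem.** *Let $U$ and $U_0$ be manifolds of dimension $k$ over $Y$ with the same limit set $P$. Suppose that $\ell_U=\ell_{U_0}$, and that $\partial[U]=\partial[U_0]$ in $\mathfrak N_{k-1}(P)$. If $U_0$ is algebraic, then so is the disjoint union of $U$ and some closed $k$-manifold.*

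The proof uses a single operation. Let $\dim H=k-1$, and let $e_1,e_2:H\times[-1,1]\to U$ be closed embeddings with disjoint images, such that $\pi e_i(h,z)-\pi e_1(h,0)\to0$ as $h\to\infty$. Cut $U$ along the two *walls* $e_i(H\times0)$, and glue the four resulting copies of $H$ in pairs in one of the two other ways. We call this a *switch*.

A switch preserves the limit set, and by additivity it preserves $\ell_U$. It changes a suitable level set by a switch, hence by a bordism, so it also preserves $\partial[U]$. The following result is proved in the Appendix.

**2.2. Proposition.** *A manifold obtained by a switch from an algebraic manifold over $Y$ is algebraic.*

The next lemma concerns manifolds with boundary. The walls are compact and neatly embedded, and the diffeomorphisms are the identity outside a compact set.

**2.3. Lemma.** *Let $M'$ be obtained from a manifold $M$ of dimension $m\geq2$ by attaching finitely many handles, as many of even index as of odd index. If $M$ and $M'$ have nonempty boundary, then they are related by a sequence of switches.*

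*Proof.* Write $\sim$ for this relation and $+$ for disjoint union. Let $B$ be the $m$-disc, and put $T_p=S^p\times D^{m-p}$ and $T_{-1}=\emptyset$.

Let $h$ be a $p$-handle on $M$. Pushing its attaching region into $M$ gives a wall which cuts off a copy of $T_{p-1}$. The disc $B$ is the union of $h$ and such a copy along the same wall. Switching these two walls gives
$$M+B\sim(M\cup h)+T_{p-1}.$$
For a trivial handle on $B$ this says that $2B\sim T_p+T_{p-1}$ for $p<m$. So, up to cancellation, $T_p$ counts as $2B$ for $p$ even and as zero for $p$ odd, and attaching a $p$-handle adds $(-1)^pB$. Therefore $M+A\sim M'+A$, where $A$ is a sum of copies of $B$ and the $T_p$. Adding more copies of the $T_p$, we may assume that $A$ is a multiple of $B$.

It remains to cancel $B$. A switch along two parallel $(m-1)$-discs near a boundary point gives $M\sim M+T_1$. A switch along walls which cut off half-discs gives $2T_1\sim B+E$, where $E$ is a boundary connected sum of two copies of $T_1$. Thus $M\sim M+B+E$, and likewise $M'\sim M'+B+E$. ∎

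*Proof of Theorem 2.1.* Let $\Sigma\subset P$ be a polyhedron. We say that $U'$ *agrees with $U$ off* $\Sigma$ if there are closed domains $N\subset U$ and $N'\subset U'$ with limit sets in $\Sigma$, together with an isomorphism between the closures of their complements. Then $\Delta=N\cup_\partial N'$ has a class
$$\delta=\partial[\Delta]\in\mathfrak N_{k-1}(\Sigma).$$
If $N$ and $N'$ are enlarged by a common piece, then up to a switch $\Delta$ changes by adding the double of that piece. Hence $\delta$ is unchanged, and it is natural for inclusions of $\Sigma$.

Suppose that $U'$ is obtained from $U_0$ by switches and agrees with $U$ off $\Sigma$, with $\delta=0$. This holds for $U'=U_0$ and $\Sigma=P$. We show how to lower $j=\dim\Sigma$, which is less than $k$.

Enlarge $N$ and $N'$ so that both have limit set exactly $\Sigma$. Append to $\pi$ a positive coordinate which tends to zero at infinity, and approximate. We may then assume that $\pi$ is a proper Nash map from $\Delta$ to the complement of $\Sigma$.

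Choose disjoint Nash $j$-cells $\sigma$, open in $\Sigma$, whose complement $\Sigma_1$ has dimension less than $j$. Choose disjoint thin tubes about them, with radii tending to zero at their frontiers. We apply Sard's theorem and the Nash isotopy lemma [CS], [FKS] to the projection and the distance function of each tube. After subdividing the cells and shrinking the tubes, the parts of $N$ and $N'$ over the tube about $\sigma$ are products
$$\sigma\times L\times(0,1),\qquad\sigma\times L'\times(0,1),$$
compatible along $\partial N$. Here $L$ and $L'$ are nonempty compact manifolds of dimension $k-j-1$ with the same boundary. On these products $\pi$ is asymptotic to the projection to $\sigma$.

Since $\ell_U=\ell_{U'}$, we have $\chi(L)=\chi(L')$. The image of $\delta$ in $\mathfrak N_{k-1}(\Sigma,\Sigma_1)=\bigoplus_\sigma\mathfrak N_{k-j-1}$ has components $[L\cup L']$. So there is a cobordism $W_\sigma$ from $L'$ to $L$ relative to the boundary.

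We can arrange that $\chi(W_\sigma)=\chi(L')$. This is automatic if $k-j$ is odd, and otherwise we add closed components. If $k-j=1$ we take $W_\sigma$ to be a product. If $k-j\geq2$, Lemma 2.3 shows that attaching $W_\sigma$ to $L'\times[0,1)$ along $L'\times0$ is achieved by switches. Remove the boundary at which the handles are attached, and multiply by $\sigma$. These switches then become switches of $U'$. Doing this for every $\sigma$, we obtain a manifold which agrees with $U$ off $\Sigma_1$.

Its class $\delta_1\in\mathfrak N_{k-1}(\Sigma_1)$ maps to $\delta=0$. So $\delta_1$ is the boundary of an element
$$([Q_\sigma])\in\mathfrak N_k(\Sigma,\Sigma_1)=\textstyle\bigoplus_\sigma\mathfrak N_{k-j}.$$
Replacing $W_\sigma$ by $W_\sigma+Q_\sigma$ makes $\delta_1$ vanish. This is allowed if $\chi(Q_\sigma)=0$. For $k-j=1$ we take $Q_\sigma$ empty, and for the other odd values of $k-j$ there is nothing to prove.

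Let $k-j$ be even. Over a generic point of a $(j-1)$-cell of $\Sigma_1$, the fibre of $\delta_1$ is the union of two manifolds with equal Euler characteristics along their common boundary. Its Euler characteristic is therefore even. This says that $\sum\chi(Q_\sigma)\sigma$ is a cycle modulo 2. By Thom's theorem it is represented by a closed $j$-manifold $C\to\Sigma$. Adding the image of $[C\times\mathbf P^{k-j}]\in\mathfrak N_k(\Sigma)$ to $([Q_\sigma])$ does not change the boundary, and it makes every $\chi(Q_\sigma)$ even. Adding null-bordant components then gives $\chi(Q_\sigma)=0$.

By induction we reach $\Sigma=\emptyset$, so that $N$ and $N'$ are compact. The double of $N$ is algebraic by the Nash–Tognoli theorem. One more switch transforms the disjoint union of $U'$ and this double into $U+\Delta$. Now apply Proposition 2.2. ∎

**2.4. Corollary.** *Let $E$ be a nonempty polyhedron and $f:E\to Y$ a semialgebraic map. Suppose that there are a compact algebraic set $E_0$ and a regular map $f_0:E_0\to Y$ with*
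$$f_0(E_0)\subset f(E),\qquad\Lambda f_{0*}\mathbf 1_{E_0}=\Lambda f_*\mathbf 1_E.$$
*Let $k$ be even and sufficiently large, and embed $E$ semialgebraically in $S^k$. Then the disjoint union of $Y\cup_fS^k$ and some closed $k$-manifold is semialgebraically homeomorphic to an algebraic set which contains $Y$ as an algebraic subset.*

*Proof.* The set $f(E)$ is a finite union of basic closed sets. Replacing each inequality $g\geq0$ by an equation $g=t^2$, we see that it is the regular image of a compact algebraic set $A$. Adding $A\times S^1$ to $E_0$, we may assume that $f_0(E_0)=f(E)$. Add also a figure eight, mapped to a point $y_0\in f(E)$.

Put $U_0=\mathbf R^k\setminus E_0$, and let $\pi$ be a regular extension of $f_0$ which tends to $y_0$ at the point at infinity of $\mathbf R^k$. The contributions of this point and of the figure eight to the Euler characteristic cancel. Put $U=S^k\setminus E$, with $\pi$ an extension of $f$.

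Since $\Lambda\mathbf 1_{S^k}=0$, we have $\ell_U=-\Lambda f_*\mathbf 1_E=\ell_{U_0}$. The classes $\partial[U]$ and $\partial[U_0]$ vanish, because the level sets bound neighbourhoods of the deleted sets. So Theorem 2.1 applies. ∎

## 3. Euler characteristics of fibres

In this section we prove the following result. In the language of [FM], the homeomorphism $h$ does not preserve the second Stiefel–Whitney homology class.

**3.1. Proposition.** *There exist a compact algebraic set $Y$ with $\Lambda\mathbf 1_Y=0$, a polyhedron $Y'$, a homeomorphism $h:Y\to Y'$, a regular map $u:Y\to S^2$, and a semialgebraic map $u':Y'\to S^2$, such that*

(i) *$u$ and $u'\circ h$ are nowhere antipodal;*

(ii) *$u_*\mathbf 1_Y$ is odd, and $u'_*\mathbf 1_{Y'}$ is generically even.*

We use PL surgery theory [W1]. Let $\mathbb T=\mathbf R^3/\mathbf Z^3$. Let $C=\{1,c\}$ and $\Pi=S_3\times C$, with the orientation character $w$ whose kernel is $S_3$.

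Let $T$ be a closed connected smooth 6-manifold with fundamental group $\Pi$ and orientation character $w$. For instance, take the product of $\mathbf P^2$ and an orientable 4-manifold with fundamental group $S_3$. For a space over $T$, a tilde denotes the four-sheeted cover given by the action of $S_3$ on $\{1,2,3,4\}$ which fixes 4. We write $K_i$ for the kernel of a degree one map on homology with coefficients in $\mathbf F_2$.

**3.2. Lemma.** *There is a normal cobordism $V\to T\times[0,1]$, from the identity to a homotopy equivalence $T'\to T$, such that*

(i) *$K_i(\widetilde V)=0$ for $i<3$, and $\dim K_3(\widetilde V)=1$;*

(ii) *the simple surgery obstruction of $V\times\mathbb T$, relative to the boundary, is zero.*

*Proof.* Let $s_1,s_2\in S_3$ be distinct transpositions, and let $\rho=s_1s_2$. In $\mathbf Z[S_3]$ put
$$a=1+s_1-s_2,\qquad a'=\rho+\rho^2+s_1-s_2,\qquad b=a's_1.$$
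We have $(s_1-s_2)^2=2-\rho-\rho^2$ and $(\rho+\rho^2)(s_1-s_2)=s_2-s_1$. Hence
$$a'a=2,\qquad\bar b\,a=s_1+\bar s_1.$$

The simple $\mathbf F_2[S_3]$-modules are the trivial module and a plane with nonzero vectors $v_1,v_2,v_3$, where $s_i$ fixes $v_i$. On the first, $a$ acts as the identity. On the second, its kernel is spanned by $v_3$, and $bv_3=v_3$. So the left ideal generated by $a$ and $b$, which contains 2, is the whole ring.

Thus $(b,a)$ is unimodular and isotropic in the hyperbolic $(-1)$-quadratic form on $\mathbf Z[\Pi]^2$, and it spans a lagrangian. Let $V$ be the Wall realization of this formation [W1, §6]. It has one 3-handle and one 4-handle, and its kernel chain complex is
$$\mathbf Z[\Pi]\xrightarrow{\ a\ }\mathbf Z[\Pi]$$
in degrees 4 and 3. The permutation module $\mathbf F_2^4$ is the sum of the plane and two trivial modules, so $a$ has corank one on it. This proves (i).

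For (ii) we use the localization sequence [R2, Chapter 3]
$$L'_{m+1}(A[\tfrac12])\to L_{m+1}(A,2)\to L^p_m(A).$$
The middle term is the cobordism group of $m$-dimensional projective quadratic Poincaré complexes which become acyclic over $A[\frac12]$. The prime indicates modules induced from projective $A$-modules. By excision (*loc. cit.*), the middle term is the same for $\mathbf Z[\Pi]$ and $\hat{\mathbf Z}_2[\Pi]$, and also for their Laurent extensions. Product with a circle commutes with the sequence. It induces maps $L^p_m(A)\to L^h_{m+1}(A[t^{\pm1}])$ and $L^h_m(A)\to L^s_{m+1}(A[t^{\pm1}])$ [R1].

Since $a'a=2$, the kernel of $V$ defines an element $x\in L_8(\mathbf Z[\Pi],2)$. We have $L^p_7(\hat{\mathbf Z}_2[\Pi])=0$, by reduction modulo the radical [W2] and the vanishing of the odd projective $L$-groups of semisimple rings [R3]. So $x$ is the image of some $y\in L'_8(\hat{\mathbf Q}_2[\Pi])$.

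The central idempotent $e=(1+c)/2$ satisfies $e+\bar e=1$, so $L^p_8(\hat{\mathbf Q}_2[\Pi])=0$. Hence $y\times S^1=0$, and therefore $x\times S^1=0$. The obstruction of $V$ thus vanishes in $L^p$ after multiplication by one circle, in $L^h$ after two, and in $L^s$ after three. ∎

**3.3. Lemma.** *There exist a compact algebraic set $L$ with $\Lambda\mathbf 1_L=2\cdot\mathbf 1_L$, a polyhedron $L'$, a PL homeomorphism $f:L\times\mathbb T\to L'\times\mathbb T$, and a PL homotopy $g:L\times\mathbb T\times[0,1]\to\mathbb T$ from $\mathrm{pr}$ to $\mathrm{pr}\circ f$, such that the generic fibres of $g$ have odd Euler characteristic.*

*Proof.* The Stiefel–Whitney numbers of a covering of even degree vanish, so $\widetilde T\to T$ is null-bordant [CF, §17]. In particular $\widetilde T$ bounds a compact connected nonorientable 7-manifold $S$. By surgery on circles we may assume that $\pi_1S=C$.

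Let $Q$ be the quotient of $S^3$ by an algebraic figure eight. Then $\chi(Q)=2$, and the link of the singular point $q$ has Euler characteristic $-2$. Attach $S$ to $T\times Q$ by the covering $\widetilde T\to T\times q$.

Realize $T$ as a nonsingular algebraic set, and apply Theorem 2.1 to $U=\operatorname{int}S$ and $U_0=T\times(\mathbf R\sqcup\mathbf R)$. Then attach $T\times Q$ by blowing down. We find that the disjoint union $L$ of $S\cup(T\times Q)$ and some closed 7-manifold is algebraic. Along $T\times q$ the link has Euler characteristic $4-2=2$, and elsewhere $L$ is a manifold of odd dimension. So $\Lambda\mathbf 1_L=2\cdot\mathbf 1_L$.

The group $L_m(\mathbf Z[C],w)$ is $\mathbf Z/2$ for $m$ even and zero for $m$ odd [W1, 13A.1]. So the normal map $S\cup\widetilde V\to S$ is normally cobordant, relative to the boundary, to a homotopy equivalence $S'\to S$, where $\partial S'=\widetilde T'$. We regard the cobordism as a normal map $W\to S\times[0,1]$, with $\partial W=S\cup\widetilde V\cup S'$.

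For any such $W$, the number $\chi(W)$ is odd. Indeed, the Wu classes of $W$ are pulled back from the target, so the intersection form on $K_4(W)$ is alternating. Hence $K_4(W)\to K_4(W,\partial W)$ has even rank. The exact sequence of kernels and Poincaré duality now give
$$\sum_i\dim K_i(W)\equiv\sum_{i\le3}\dim K_i(\partial W)=\sum_{i\le3}\dim K_i(\widetilde V)=1.$$
Since $\chi(S)=\frac12\chi(\widetilde T)=2\chi(T)$ is even, $\chi(W)$ is odd.

By Lemma 3.2 there is a normal cobordism $B$, relative to the boundary, from $V\times\mathbb T$ to an $s$-cobordism $H_T$. The Whitehead groups of $C\times\mathbf Z^m$ vanish. So, by Shaneson splitting, the obstruction of $(W\times\mathbb T)\cup\widetilde B$ lies in
$$L^s_{11}(\mathbf Z[C\times\mathbf Z^3],w)=\bigoplus_{J\subset\{1,2,3\}}L_{8+|J|}(\mathbf Z[C],w).$$
The summand with $J=\emptyset$ consists of the products with $\mathbb T$. We remove this component by changing $W$ and $S'$, using Wall realization. Passing to the cover of $\mathbb T$ with group $(\mathbf Z/2)^3$ multiplies the $J$-component by $2^{|J|}$, which removes the others.

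We may therefore assume that $(W\times\mathbb T)\cup\widetilde B$ is normally cobordant, relative to the boundary, to an $s$-cobordism $H_S$ from $S\times\mathbb T$ to $S'\times\mathbb T$ with side $\widetilde H_T$.

Choose a product structure on $H_T$, lift it to $\widetilde H_T$, and extend it to $H_S$. Define $L'$ from $S'$ and $T'$ as $L$ was defined, with the same closed components. The product structures give $f$, and the maps of $H_T$ and $H_S$ to $\mathbb T$ give $g$.

The contributions of $\widetilde H_T$, of $H_T\times Q$, and of the closed components to the Euler characteristic of a fibre of $g$ are even. The generic fibre of $H_S$ is bordant, relative to its boundary, to the union of $W$ and a fibre of $\widetilde B$ along $\widetilde V$. The last two spaces are four-sheeted covers. So the Euler characteristic of the generic fibre of $g$ is congruent to $\chi(W)$. ∎

*Proof of Proposition 3.1.* By topological invariance $\Lambda\mathbf 1_{L'}=2\cdot\mathbf 1_{L'}$. Since $\int\Lambda=0$, we have $\chi(L)=\chi(L')=0$. Let
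$$Y=S^2\times\big((L\times S^1)/(L\times\mathrm{point})\big),$$
and let $u$ be the projection. Then $Y$ is algebraic, $\Lambda\mathbf 1_Y=0$, and $u_*\mathbf 1_Y=1$.

Lift $f$ and $g$ to the universal cover of $\mathbb T$, and identify $L\times\mathbf R^3$ with $L'\times\mathbf R^3$. We get two projections $x,x'$ to $\mathbf R^3$, joined by a homotopy $g_\tau$ which stays at bounded distance from $x$. The space $Y$ is the compactification of $\{|x|>1\}$ in which both ends converge to one sphere $S^2$ by $x/|x|$.

Take $1\ll r\ll R$. Let $Y'$ be obtained from the polyhedron $\{|x|\geq1,\ |x'|\le R\}$ by mapping its two boundary parts to one sphere $S^2$, by $x/|x|$ and $x'/|x'|$. Shrink the collar $\{|x'|\geq R-1\}$ radially onto $\{R-1\le|x'|<R\}$. Since $x/|x|-x'/|x'|$ tends to zero at infinity, this extends to a homeomorphism $h:Y\to Y'$.

Let $s$ be a semialgebraic function of $|x|$ with values in $[0,1]$, equal to 0 for $|x|\le r$ and to 1 for $|x|\geq2r$. Put $x''=g_s$ and $u'=x''/|x''|$. Then (i) holds.

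Let $Z=\{|x'|\le R\}$. Let $\Phi$ be the pushforward of $\mathbf 1_{Z\times[0,1]}$ by the homotopy $g_{\max(s,\tau)}$ from $x''$ to $x'$. Modulo 2, the link of $\mathbf 1_{Z\times[0,1]}$ is the characteristic function of the boundary. Since $\chi(L')=0$, only $Z\times0$ contributes to its pushforward. So
$$\Lambda\Phi\equiv x''_*\mathbf 1_Z.$$
By Lemma 3.3, $\Phi$ is generically odd near the unit sphere. Near the sphere of radius $R$ it is zero. On a generic ray $\Lambda\Phi$ records the jumps of $\Phi$ modulo 2. Therefore $x''_*\mathbf 1_Z$ has odd integral over the open segment between the two spheres.

The corresponding fibre of $u'$ consists of the inverse image of this segment and one more point. This proves (ii). ∎

## 4. A coloured space with two triangulations

Let $Y$, $Y'$ and $h$ be as in Proposition 3.1, with inclusions $\iota:Y\subset\mathbf R^l$ and $\iota':Y'\subset\mathbf R^l$. The manifold
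$$N=S^2\times(\mathbf P^1)^l\times(\mathbf P^1)^l\times\mathbf P^1$$
has odd dimension. We embed $Y$ and $Y'$ in $N$ by $(u,\iota,0,0)$ and $(u',0,\iota',0)$. The next lemma is proved by Klee's argument [Kl].

**4.1. Lemma.** (i) *The map $h$ extends to a homeomorphism of $N$ which is isotopic to the identity.*

(ii) *Every homeomorphism between compact subsets of $\mathbf R^m\subset S^{2m}$ extends to $S^{2m}$.*

*Proof.* Part (ii) is Klee's theorem. For (i), identify $\mathbf R\subset\mathbf P^1$ with $(-\frac12,\frac12)\subset\mathbf R/\mathbf Z$. By 3.1(i) and Tietze's theorem there are continuous maps $\xi$, $\alpha$, $\beta$ on $(\mathbf R/\mathbf Z)^l$, with values in $\mathfrak{so}(3)$, $\mathbf R^l$, $\mathbf R^l$, such that for $y\in Y$,
$$e^{\xi(\iota y)}u(y)=u'(hy),\qquad\alpha(\iota y)=\iota'hy,\qquad\beta(\iota'hy)=\iota y.$$
On the first three factors of $N$, apply $(s,p,q)\mapsto(e^{\xi(p)}s,\,p,\,q+\alpha(p))$ and then $(s,p,q)\mapsto(s,\,p-\beta(q),\,q)$. ∎

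Our colours lie in $\mathbf F_2^9$, with basis $a,b,c,d,e$ and $r_v$, where $v$ runs over the set $\mathcal V=\{p,q_a,q_b,q_c\}$.

Let $\Gamma$ be the graph with vertex set $\mathcal V$ which is the union of six closed paths without common edges. They are indexed by the unordered pairs $\{x,y\}$ of elements of $\{a,b,c\}$, with $x=y$ allowed. The path $\{x,y\}$ consists of

- an edge from $p$ to $q_x$, of colour $x$;
- an edge from $q_x$ to $q_y$, of colour $0$;
- an edge from $q_y$ to $p$, of colour $y$.

Every colour which occurs at a vertex occurs there on exactly four half-edges. The *shifted* colour of an edge is obtained by adding $d$ on the path $\{a,b\}$, adding $e$ on the paths $\{a,a\}$ and $\{a,c\}$, and adding nothing on the other paths.

Let $t$ be the coordinate on $\mathbf P^1$. Let $X_1$ be the quotient of
$$\big((Y\times\Gamma)\cup(N\times\mathcal V)\big)\times\mathbf P^1$$
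in which the fibres over $t=\pm1$ are projected to copies of $N$, and the fibre over $t=\infty$ is collapsed to a point $\infty$. It is an algebraic set, obtained by blowing down from copies of $N\times\mathbf P^1$ and $Y\times S^1\times\mathbf P^1$.

We colour $X_1$ as follows. Over $t=\pm1,\infty$ the colour is 0. Elsewhere, a point over the vertex $v$ has colour $r_v$. A point over an open edge has the colour of that edge if $|t|<1$, and its shifted colour if $|t|>1$.

This colouring is algebraic. Indeed, any choice of signs on the arcs of a subdivided circle is realized by a polynomial, and the shifts are realized by the sign of $1-t^2$.

Let $R\subset X_1$ be the image of $N\times\mathcal V\times[-1,1]$. Thus $R=N\times\Theta$, where $\Theta$ is the graph with two vertices $\pm1$ joined by four edges $I_v$. For $x\in\{0,a,b,c\}$, let $E_x$ be the union of $R$ and the set of points of colour $x$ with $|t|<1$.

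Let $k=2m$ be large. Embed $E_x$ in $\mathbf R^m$, inside a sphere $S_x$ of dimension $k$. Glue the four spheres to $X_1$ along the sets $E_x$, and give $S_x\setminus R$ the colour $x$.

**4.2. Lemma.** *After adding closed $k$-manifolds of colour $0$, the resulting space $X$ is an algebraic set, and it is algebraically coloured.*

*Proof.* Since $\dim N$ is odd,
$$\Lambda\mathbf 1_R=-2\cdot\mathbf 1_{N\times\{\pm1\}}=-\Lambda\mathbf 1_{N\times\{\pm1\}}.$$
Let $f_v:Y\times S^1\to Y\times\bar I_v$ be the regular map which folds the circle onto the interval.

The set $E_x\setminus R$ contains one product of $Y$ and an open 2-cell for each edge of colour $x$. Since $\Lambda\mathbf 1_Y=0$, an edge from $v$ to $v'$ contributes $-\frac12(f_{v*}\mathbf 1+f_{v'*}\mathbf 1)$ to $\Lambda\mathbf 1_{E_x}$. Half-edges of colour $x$ come in fours, and $\Lambda\mathbf 1_{Y\times S^1}=2$. Hence
$$\Lambda\mathbf 1_{E_x}=-\Lambda\Big(\mathbf 1_{N\times\{\pm1\}}+\sum_vf_{v*}\mathbf 1_{Y\times S^1}\Big),$$
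where $v$ runs over the vertices at which $x$ occurs.

So Corollary 2.4 applies to the inclusion of $E_x$. For $E_0$ we take the product of a figure eight with the disjoint union of $N\times\{\pm1\}$ and the copies of $Y\times S^1$. Apply the corollary to the four colours in turn. The added sets are Zariski locally closed, and we may take the closed manifolds to have the same colour as the sphere with which they were added, so the colouring remains algebraic.

To give the closed manifolds colour 0 instead, we treat them separately. Let $M_x$ be the closed manifold added with $S_x$. It remains to see that $M_x$ can be removed. Its Euler characteristic can be made zero, and it can be made null-bordant, by adding closed algebraic manifolds: add a second copy of $M_x$, and then null-bordant components. By [KKNO, Chapter 4], null-bordant closed manifolds with zero Euler characteristic are trivial in the group generated by switches. The sum can therefore be absorbed into $S_x\setminus E_x$ by switches along closed walls, with cancellation as in Lemma 2.3. By Proposition 2.2 the result is algebraic. ∎

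The last paragraph is only a convenience. Nothing below changes if each $M_x$ is kept with the colour $x$.

The parts of $Y\times\Gamma\times(-1,1)$ have now disappeared inside $R$ and the spheres. Apart from closed components, $X$ is the union of the image of $N\times\mathcal V\times\mathbf P^1$, four spheres containing $R$, and the images of $Y\times\Gamma\times[1,\infty]$ and $Y\times\Gamma\times[-\infty,-1]$.

Let $X'$ be the coloured polyhedron obtained by replacing $Y\times\Gamma\times[1,\infty]$ with $Y'\times\Gamma\times[1,\infty]$.

**4.3. Lemma.** *There is a homeomorphism $X\to X'$ which preserves colours.*

*Proof.* On $N\times\mathcal V\times\mathbf R$ use the identity for $t\le-1$, the isotopy of 4.1(i) for $|t|\le1$, and its final homeomorphism for $t\geq1$. This extends over the products with $\Gamma$, and over $\infty$. By 4.1(ii) its restriction to $R$ extends to each sphere. ∎

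Let $F\subset R$ be the union of the mapping cylinders of $u$ and $u'$, embedded in $N\times\bar I_p$ as the set of points
$$\big((u(y),\,s\iota(y),\,0,\,0),\,-s\big),\qquad\big((u'(y'),\,0,\,s\iota'(y'),\,0),\,s\big),\qquad0\le s\le1.$$
The two cylinders meet in a sphere $S^2$ over $t=0$.

By a *modification* of $X'$ we mean a coloured polyhedron obtained by replacing $S_a$ with any polyhedron which contains $R$ and has colour $a$ outside $R$. In particular $X'$ is a modification of itself.

**4.4. Proposition.** *Suppose that a modification of $X'$ is homeomorphic, preserving colours, to an open and closed subset of an algebraically coloured polyhedron. Then the images of $R$ and $F$ are not both semialgebraic.*

*Proof.* The shifted colours at the four vertices are listed below, together with functions $\lambda_v$ which vanish on all other colours.

| $v$ | shifted colours at $v$ | $\lambda_v=1$ on |
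|---|---|---|
| $p$ | $a+d,\ b+d,\ a+e,\ c+e,\ b,\ c$ | $a+d$ |
| $q_a$ | $d,\ a+d,\ e,\ a+e$ | $d,\ a+d$ |
| $q_b$ | $0,\ b,\ d,\ b+d$ | none |
| $q_c$ | $0,\ c,\ e,\ c+e$ | none |

Let $\psi$ be the characteristic function of the set consisting of
$$a+b,\quad d+e,\quad a+d+e,\quad a+b+d,\quad a+c+d,\quad a+c+d+e,$$
$$r_p+a+d,\quad r_{q_a}+d,\quad r_{q_a}+a+d.$$
These are exactly the sums of two colours at one vertex $v$, including $r_v$, on which $\lambda_v$ differs. The nonzero sums of two shifted colours at one vertex on which $\lambda_v$ agrees are
$$a,\ b,\ c,\ d,\ e,\ a+c,\ b+c,\ b+d,\ c+e,$$
$$b+c+d,\ a+b+e,\ a+c+e,\ b+c+e,\ a+b+d+e,\ b+c+d+e.$$
None of them is in the set. So (1.3) holds with $\lambda=\lambda_v$ at the points over $v$ with $1<|t|<\infty$. At all other points outside $R\cup\{\infty\}$ the colouring is locally constant, and (1.3) holds with $\lambda=0$.

Suppose that $R$ and $F$ are semialgebraic in the new structure, and let $\Psi$ be given by Proposition 1.2. Links may be computed in either structure. The sum of $\lambda_v$ over the half-edges at $v$ is 1 for $v=p$, and it is even for the other vertices. Therefore, outside $R\cup\{\infty\}$, we have $\Psi\equiv\mathbf 1_Z$, where
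$$Z=\big(Y\times p\times(-\infty,-1)\big)\cup\big(Y'\times p\times(1,\infty)\big).$$
Since $\Psi$ is Euler and $\infty\notin R$, it follows that
$$\Lambda(\Psi|_R)\equiv\mathbf 1_{Y\times\{-1\}}+\mathbf 1_{Y'\times\{1\}}.$$

On the other hand, a computation in $X'$ gives
$$\Lambda\mathbf 1_F\equiv\mathbf 1_{Y\times\{-1\}}+\mathbf 1_{Y'\times\{1\}}+\varphi,$$
where $\varphi=u_*\mathbf 1_Y+u'_*\mathbf 1_{Y'}$ is supported on $S^2\subset F$. By Proposition 3.1, $\varphi$ is odd on a dense open subset of this sphere. Thus
$$\varphi\equiv\Lambda(\mathbf 1_F+\Psi|_R).$$
In particular $\varphi$ is constructible modulo 2 in the new structure, and the sphere is semialgebraic there.

Let $g:R\to S^2$ be semialgebraic in the new structure and homotopic to the projection. It has degree one on the sphere, so $g_*\varphi$ is generically odd. But $g_*\varphi\equiv\Lambda g_*(\mathbf 1_F+\Psi|_R)$, and the link of a constructible function on a surface is generically zero. This is a contradiction. ∎

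## 5. Topology of real algebraic sets

We first remove the colours. Let $Z$ be a polyhedron and $\sigma:Z\to\{\pm1\}$ a constructible function. Let $I\subset S^1$ be an open half circle. On $Z\times S^1$ put
$$\varphi=1-2\,\sigma\times\mathbf 1_I.$$

Write $\varphi=\sum m_i\mathbf 1_{F_i}$, using the canonical decomposition of [MP1, A.7]. The $F_i$ are closed, and they depend only on the topology and on $\varphi$. For each integer $j$ fix a graph $G_j$ with Euler characteristic $j$. Let $E$ be the disjoint union of $Z\times S^1\times S^1$ and the products $F_i\times G_{m_i}$. The projection $f:E\to Z\times S^1$ is surjective, and $f_*\mathbf 1_E=\varphi$.

Given an even number $k'\geq4\dim E+2$ and a closed $k'$-manifold $M$, embed $E$ in $\mathbf R^{k'/2}\subset S^{k'}$ and put
$$Z^\sharp=\big((Z\times S^1)\cup_fS^{k'}\big)\sqcup M.$$

**5.1. Lemma.** (i) *For fixed $k'$ and $M$, a homeomorphism $h$ of pairs $(Z,\sigma)$ induces a homeomorphism of the spaces $Z^\sharp$ which extends $h\times\mathrm{id}$.*

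(ii) *If $Z$ is algebraic and $\sigma\in A(Z)$, then for suitable $k'$ and $M$ the space $Z^\sharp$ is an algebraic set which contains $Z\times S^1$ as an algebraic subset.*

(iii) *If $Z$ is Euler, then so is $Z^\sharp$. The function $\theta=\frac12\Lambda\mathbf 1_{Z^\sharp}$ is odd exactly on $Z\times\partial I$, and there it equals $D\sigma$.*

*Proof.* Part (i) follows from 4.1(ii). In (ii), $\varphi$ is algebraically constructible, so it has the form $f_{0*}\mathbf 1_{E_0}$; negative coefficients are realized by products with a figure eight. Thus Corollary 2.4 applies.

For (iii), note that $\mathbf 1_{Z^\sharp}$ is the sum of $2\sigma\times\mathbf 1_I$ and the pushforward of $\mathbf 1_{S^{k'}\sqcup M}$. The latter has zero link. So
$$\theta=\Lambda(\sigma\times\mathbf 1_I)=\sigma\times\mathbf 1_I+D\sigma\times\mathbf 1_{\bar I}.$$
Since $Z$ is Euler, both $\sigma$ and $D\sigma$ are odd. ∎

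Now let $Z$ be coloured, with signs $\sigma_1,\dots,\sigma_9$. Put $Z_0=Z$ and $Z_j=Z_{j-1}^\sharp$, formed with the function which equals $\sigma_j$ on $Z\times(\partial I)^{j-1}$ and 1 elsewhere. Let $Z^*=Z_9$.

By 4.2 and 5.1(ii) we can choose the nine dimensions and closed manifolds so that $X^*$ is algebraic. We use these same choices for every $Z$ with $\dim Z=\dim X$. All the spaces $Z^*$ then have the same dimension $d$.

**5.2. Lemma.** *If $Z$ is Euler and $Z^*$ is homeomorphic to an algebraic set, then the image of $Z\times(\partial I)^9$ is algebraically coloured.*

*Proof.* Identify $Z^*$ with the algebraic set. Suppose that the characteristic function of $Z_j\times(\partial I)^{9-j}$ is algebraically constructible, as it is for $j=9$. Then so is its half-link $\theta$, and so is the characteristic function of the odd set of $\theta$.

By 5.1(iii) and topological invariance, this odd set is $Z_{j-1}\times(\partial I)^{10-j}$. Restricting $\theta$ to it and applying $D$, we recover the sign used to form $Z_j$. The lemma follows by descending induction, on restricting these signs to $Z\times(\partial I)^9$. ∎

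*Proof of Theorem B.* By 4.3 and 5.1(i), the polyhedron $(X')^*$ is homeomorphic to the algebraic set $X^*$. The space $X'$ is Euler, being homeomorphic to $X$. A semialgebraic homeomorphism from $(X')^*$ to an algebraic set would take $R$ and $F$ to semialgebraic sets. This contradicts 5.2 and 4.4. ∎

To prove Theorem A we mark $F$ in a way which is topologically visible exactly when a given group is nontrivial. We use Novikov's theorem (see [CL]). For each $m\geq5$ there is a computable sequence $\Sigma_i$ of triangulated PL homology $m$-spheres such that the set $\{i:\pi_1\Sigma_i=1\}$ is recursively enumerable but not recursive. The simply connected $\Sigma_i$ are PL spheres.

*Proof of Theorem A.* Recall that $F\subset R\subset S^m\subset S_a$, and that $S^m$ has a product neighbourhood $S^m\times\mathbf R^m$ in $S_a$. Let $\delta$ be the distance to $F$ in $S^m$, and let $\Delta$ be an $m$-simplex in $\mathbf R^m\setminus0$. The set
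$$\{(y,\delta(y)v):y\in S^m,\ v\in\Delta\}$$
is the quotient of $S^m\times\Delta$ by the projection $F\times\Delta\to F$.

Let $B_i$ be $\Sigma_i$ minus an open $m$-simplex, with its boundary identified with $\partial\Delta$. Replace the set above by the corresponding quotient of $S^m\times B_i$. This gives a modification $X'_i$ of $X'$. It is Euler, because $B_i$ is a homology ball and the Euler characteristics of links are unchanged.

The finitely many fixed sets and maps in the construction may be taken to be defined over the real algebraic numbers. Products, closures, adjunctions, embeddings and triangulations are effective over this field. So a triangulation of $(X_i')^*$ can be computed from $i$. We claim that
$$(X_i')^*\text{ is homeomorphic to a real algebraic set}\iff\pi_1\Sigma_i=1.$$

If $\pi_1\Sigma_i=1$, then $B_i$ is a ball. So $X'_i$ is homeomorphic to $X'$, and hence to $X$, preserving colours. Therefore $(X'_i)^*$ is homeomorphic to $X^*$.

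Suppose that $\pi_1\Sigma_i\neq1$, and that $(X'_i)^*$ is homeomorphic to an algebraic set. By Lemma 5.2, $X'_i$ is homeomorphic to an open and closed subset of an algebraically coloured polyhedron. In this new structure the set $U$ of points of colour $a$ is semialgebraic. So is $R=\bar U\setminus U$.

We show that $F$ is the set of points $y\in R$ such that every neighbourhood of $y$ contains a loop of $U$ which is essential in $U$. If $y\notin F$, then $\bar U$ is a manifold near $y$, in which $R$ has codimension at least three. So small loops are inessential.

If $y\in F$, then every neighbourhood of $y$ contains a fibre $y'\times B_i$ with $y'\notin F$. The projection $(S^m\setminus F)\times B_i\to B_i/\partial B_i$ extends by a constant to a continuous map on $U$. On the fibre it induces an isomorphism of fundamental groups. So the fibre contains an essential loop.

In the new structure choose a triangulation compatible with $\bar U$ and $R$. The property just considered is constant on each open simplex. Hence $F$ is semialgebraic, contrary to Proposition 4.4.

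This proves the claim, and both assertions of the theorem follow from Novikov's theorem. ∎

**5.3. Corollary.** *Let $\mathcal C_1,\mathcal C_2,\dots$ be a uniformly decidable sequence of conditions on finite simplicial complexes, each of them necessary for being homeomorphic to a real algebraic set. Then some complex of dimension $d$ satisfies all of them and is not homeomorphic to a real algebraic set.*

*Proof.* Otherwise, testing the conditions would enumerate the complexes of dimension $d$ which are not homeomorphic to algebraic sets. ∎

## Appendix: Proof of Proposition 2.2

A function on an algebraic set is called *small* if it and its first few derivatives are bounded by a suitably chosen positive semialgebraic function. The regular functions $c(1+|x|^2)^{-M}$ can be made as small as we wish.

A function is *radical* if it is obtained from regular functions by ring operations and square roots of everywhere positive functions. By Mostowski's theorem [BCR, §2.7], two disjoint closed semialgebraic sets are separated by the sign of a function $\sum P_i\sqrt{Q_i}$, where the $P_i$ and $Q_i$ are polynomials and $Q_i>0$.

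We cannot in general make a wall algebraic. We shall make many parallel copies of it algebraic, and then switch exactly one of them.

**A.1. Lemma.** *Let $U\subset\mathbf R^N$ be a nonsingular algebraic set, and let $\Omega\subset U$ be a closed semialgebraic domain bounded by a Nash hypersurface $H$. Fix an outer normal collar of $H$, with coordinate $z\geq0$. There is a regular function $G$ on $U$ whose zero set is a nonempty union of disjoint graphs over $H$ in this collar, with $\partial_zG\neq0$ on it.*

*Proof.* Suppose that a radical function $G=f+g\sqrt Q$ has this property, where $f,g,Q$ involve fewer radicals. For $\varepsilon$ small, positive and regular, consider
$$\big(G^2-\varepsilon^2\sqrt Q\big)\big((f-g\sqrt Q)^2+\varepsilon^2\sqrt Q\big).$$
This is a polynomial in $f,g,Q,\varepsilon$. Its second factor is positive, and its first factor vanishes transversally on two parallel copies of each graph. So it suffices to find a radical $G$.

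Let $\nu$ be the outer unit normal of $H$. Stratify $H$ so that each stratum $Z$ lies in the nonsingular part of its Zariski closure, and so that on $Z$ the field $\nu$ is within $1/10$ of a constant vector $\nu_Z$. We treat the strata in order of increasing dimension. For each we construct an open set $\{c_Z<0,\ m_Z<0\}$, and we denote by $B$ the union of those already constructed.

The set $Z\setminus B$ is closed in $U$. Choose semialgebraic sets $Z_1,Z_2\subset Z$, closed in $U$, with $Z\setminus B\subset\operatorname{int}Z_1$ and $Z_1\subset\operatorname{int}Z_2$.

On a Zariski neighbourhood of $Z$ there is a regular map to $\mathbf R^N$ which vanishes on $Z$, and whose differential along $Z$ is the projection to the normal space of $Z$ in $U$. Multiply it by $p^2/(p^2+\varepsilon)$, where $p$ is a common denominator. We get a regular map $v$ on $U$ which vanishes on $Z$ and has nearly the same differential along $Z_2$. For a small positive regular function $r$, put
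$$c_Z=|v+r\nu_Z|^2-4r^2.$$

Over $Z_2$ the set $\{c_Z\le0\}$ is a thin tube about $Z$. On the part of this tube where $z\geq0$ we have $\langle v,\nu\rangle\geq-o(r)$. Hence on that part
$$\partial_zc_Z=2\langle v+r\nu_Z,\nu\rangle+o(r)>0.$$

Let $m_Z$ be a radical function which is negative on the tube over $Z_1$, and positive on the closure of the part of $\{c_Z\le0\}$ outside the tube over $Z_2$. If $r$ is small, the set $\{c_Z\le0,\ m_Z=0\}$ lies in $B$.

At the end $B\supset H$. Let $m_0$ be a radical function which is negative on $\Omega\setminus B$ and positive on the closure of $U\setminus\Omega$. Put
$$\phi=\min\big(m_0,\ \min_Z\max(c_Z,m_Z)\big).$$
Then $\phi$ is negative on $\Omega$, and positive outside the union of $\Omega$ and a thin collar. Near each of its zeros it is a minimum of functions $c_Z$ with $\partial_zc_Z>0$.

Replace each maximum or minimum of two functions $f,g$ by $\frac12\big(f+g\pm\sqrt{(f-g)^2+\varepsilon^2}\big)$, with $\varepsilon$ small. The resulting radical function has the same sign properties, and its $z$-derivative is positive at every zero. So its zero set is one graph. ∎

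By a *standard cover* we mean a regular map $p:\widetilde R\to\mathbf R^N$, with $\widetilde R$ a nonsingular algebraic set, which is a trivial finite Nash covering whose sheets are distinguished by the signs of nowhere zero regular functions.

**A.2. Lemma.** *Finitely many Nash functions on a nonsingular algebraic set $D\subset\mathbf R^N$ become regular on the inverse image of $D$ in some standard cover.*

*Proof.* Extend the functions to $\mathbf R^N$ [BCR, §8.9]. By the Artin–Mazur theorem [BCR, §8.4] there is a nonsingular algebraic set $V$, one component of which projects diffeomorphically to $\mathbf R^N$, such that on this component the functions are given by polynomials.

Let $\sum P_i\sqrt{Q_i}$ be positive on this component and negative on the others. Define $\widetilde R$ over $V$ by the equations $t_i^4=Q_i$ and $t_0^2=\sum P_it_i^2$. ∎

By a *nodal curve* we mean a finite union of circles with some pairs of points identified. Each node has two smoothings. The following lemma is an instance of Barrington's construction [Ba].

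**A.3. Lemma.** *For every $r\geq1$ there is a nodal curve $C$ with two marked smooth points, together with a rule which chooses the smoothing of each node according to one of $r$ given signs, such that the following holds. If all the signs are positive, the smoothed curve is one circle. Otherwise it consists of two circles, each containing one marked point.*

*Proof.* A *gate* for a condition on the signs is a four-valent graph with four free ends, with the following data and properties. At each vertex, one of the signs chooses between two of the three pairings of the half-edges. For every choice of signs the result consists of two arcs and no circles. The free ends are paired in one fixed way if the condition is false, and in another fixed way if it is true.

A single vertex is a gate for the positivity of one sign. Any gate may be regarded as acting on two strands, by the identity if the condition is false and by the transposition if it is true.

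Given gates for two conditions, let the first act on strands 1, 2 and the second on strands 2, 3. Place the first, the second, the first and the second in series. The result is a 3-cycle if both conditions hold, and the identity otherwise. Join the outputs 1 and 3. No circle appears, and the remaining output is connected to the second input exactly when the permutation is the identity. So we have a gate for the conjunction.

By induction there is a gate for the positivity of all the signs. Join its free ends by two marked edges, following the pairing for the false case. At each vertex let the branches of $C$ follow the unused third pairing. ∎

Suppose that nonsingular algebraic sets of dimension $k$ are glued along disjoint pairs of biregularly isomorphic nonsingular hypersurfaces. The result is an affine variety $X$ [Fe], with ordinary double points along the glued hypersurface $\Delta$. Let $\nu_1,\nu_2$ be the normal bundles of $\Delta$ in the two branches.

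**A.4. Lemma.** *The smoothing of $X$ determined by a nowhere zero regular section of $\nu_1\otimes\nu_2$ is realized by a nonsingular algebraic set, arbitrarily close to $X$ in some ambient variety.*

*Proof.* Embed $X$ in $\mathbf R^N$. It is a local complete intersection, so its conormal module is projective. This module is induced by a regular map to a Grassmannian $\mathbb G$. Replace $X$ by the graph of this map in $A=\mathbf R^N\times\mathbb G$. Its conormal module $I/I^2$ is then the restriction of the dual of an algebraic vector bundle $\xi$ on $A$.

Lift this isomorphism to a map $\xi^*\to I$. We obtain a regular section $s$ of $\xi$ which generates $I$ on a Zariski open neighbourhood $A'$ of $X$. We regard $A'$ as a nonsingular algebraic set.

Along $\Delta$ the cokernel of $ds$ is $\nu_1\otimes\nu_2$. Lift the given section to a regular section $\eta$ of $\xi$. Consider the set $\{s=\varepsilon\eta\}\subset A'$, for $\varepsilon$ small, positive and regular. It lies in any prescribed semialgebraic neighbourhood of $X$.

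Away from $\Delta$ the section $s$ is transverse to zero, so this set is a graph over $X$. Near $\Delta$, all but one of the equations cut out a manifold of dimension $k+1$. By the Morse lemma with parameters, the last equation says that $z_1z_2$ equals a small nowhere zero function with the prescribed sign. ∎

*Proof of Proposition 2.2.* Let $U$ be nonsingular algebraic and $\pi$ regular. We may take $H$ and the $e_i$ to be Nash. Apply Lemma A.1 to $e_i(H\times[-\frac12,\frac12])$. After reparametrizing the collars we obtain regular level sets
$$D_i=e_i(H\times\text{a finite set}),\qquad i=1,2.$$

By a *stack* we mean a nonsingular algebraic set with a trivial finite Nash covering onto $H$. Starting from $D_i$, we attach new components to $U$ along stacks, and we call the stacks which appear in these components *available on side $i$*. We use two operations.

First, if $D$ is available, we attach $D\times S^1$ along one fibre. The other fibres provide arbitrarily many copies of $D$.

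Second, let $\phi:D\to\mathbf R^N$ be regular, and let $p:\widetilde R\to\mathbf R^N$ be a standard cover. Let $\theta_1$ be the first coordinate on $S^1$, and put
$$P=\{(x,\theta,y)\in D\times S^1\times\widetilde R:\ p(y)=\theta_1\phi(x)\}.$$
This is a trivial Nash covering of $D\times S^1$. Its fibre over a point with $\theta_1=0$ is a disjoint union of copies of $D$, and we attach $P$ along such copies. Its fibre over the point with $\theta_1=1$ is $\phi^*\widetilde R$, which thus becomes available.

Topologically, these operations attach to the $i$th collar the product of $H$ with a tree of circles. Any smoothing of the new double points gives back the collar, and the available stacks become families of parallel walls.

We claim that some stack is available on both sides. By Lemma A.2, the Nash maps from $D_1$ to the sheets of $D_2$ become regular on a stack available on side 1. Take one copy of this stack for each sheet. We obtain a stack $A$, available on side 1, with a regular map $\phi:A\to D_2$ over $H$ which is a trivial Nash covering.

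The sections of $\phi$ become regular on the inverse image $B$ of $D_2$ in a standard cover $\widetilde R$. The stack
$$\widetilde H=\phi^*\widetilde R=A\times_{D_2}B$$
is available on side 1. The regular sections identify it with a disjoint union of copies of $B$, so it is also available on side 2.

Apply Lemma A.2 once more, to a locally constant function which is positive on just one sheet of $\widetilde H$. After passing to the resulting cover, we have nowhere zero regular functions $s_1,\dots,s_r$ on $\widetilde H$ which are all positive on exactly one sheet.

Let $C$ be the curve of Lemma A.3. Attach $\widetilde H\times C$ to the copies of $\widetilde H$ on the two sides, at the two marked points. Call the resulting variety $X$.

The map $\pi$ extends regularly to $X$. On the components attached to side $i$ we pull it back from $D_i$. On $\widetilde H\times C$ we interpolate linearly, using a regular function on $C$ with values 0 and 1 at the marked points. On all the new components the extension is asymptotic to $\pi e_1(h,0)$.

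The normal bundles of all the glued hypersurfaces are regularly trivial. Apply Lemma A.4, multiplying the trivialization at each node of $C$ by the appropriate function $\pm s_j$. We obtain an algebraic manifold over $Y$.

Over every sheet of $\widetilde H$ but one, the curve $C$ becomes two circles, and each is absorbed into one of the collars. Over the remaining sheet it becomes a single circle which joins the two collars, and the effect is a switch. The choice of smoothing at one of the marked points gives either of the two possible switches. ∎
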